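\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sA}{\mathsf A}
\newcommand{\sC}{\mathsf C}
\newcommand{\sH}{\mathsf H}
\newcommand{\sd}{\mathsf d}
\newcommand{\td}{\tilde{\mathsf d}}
\newcommand{\CT}{\operatorname{CT}}
\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\QDM}{\operatorname{QDM}}
\newcommand{\corr}[1]{\langle\!\langle #1\rangle\!\rangle}

\title[The DHT conjecture for quantum D-modules]
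{The Doran--Harder--Thompson conjecture\\ for quantum D-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the Doran--Harder--Thompson conjecture at the level of quantum D-modules, for every projective Tyurin degeneration $V\rightsquigarrow X_1\cup_DX_2$ in every dimension. From relative Gromov--Witten invariants we construct an algebraic filtered D-module on $\PP^1$ over the Novikov ring. On an annulus it is the quantum D-module of $D$. Its Fourier--Laplace transforms over two discs are the quantum D-modules of $X_1$ and $X_2$, and its de Rham cohomology gives that of $V$. No nefness or toric hypothesis is needed. As a corollary, the Yukawa coupling of $D$ along the annulus is rational, and the $J$-functions of $V$ and $D$ are related by a contour integral.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $V$ be a Calabi--Yau manifold that degenerates to a union $X_1\cup_DX_2$ of two smooth varieties meeting in a common anticanonical divisor \cite{Tyu}. The mirror of each pair $(X_i,D)$ should be a Landau--Ginzburg model, that is, a family of mirrors of $D$ over a disc. Doran, Harder and Thompson \cite{DHT} conjectured that the two models glue to a fibration $\check V\to\PP^1$ whose total space is mirror to $V$, and they checked the resulting identity of Euler numbers. Kanazawa \cite{Kan} proved the conjecture for elliptic curves. Doran--Kostiuk--You \cite{DKY} proved gluing formulas for the periods of toric complete intersections, and Barrott--Doran \cite{BD} constructed the fibration when there is a compatible toric degeneration. These three results start from an explicit mirror.

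Mirror symmetry turns the conjecture into a statement about Gromov--Witten invariants alone. Let $\cM$ be the Gauss--Manin system of $\check V\to\PP^1$ in the middle degree. Writing $\QDM$ for the quantum D-module and $\mathrm{FL}$ for the Fourier--Laplace transform, one expects
\begin{equation}\label{eq:expect}
\begin{gathered}
\cM|_{\text{annulus}}=\QDM(D),\qquad
\mathrm{FL}(\cM|_{\text{disc}_i})=\QDM(X_i),\\
H^1_{\mathrm{dR}}(\PP^1,\cM)=\QDM(V).
\end{gathered}
\end{equation}

This raises two questions. The first is whether a gluing of this kind follows from the degeneration formula. Even for toric complete intersections, \cite[Section 1.3]{DKY} leaves the relation between the two open. The second is whether positivity is needed. The relation between $\QDM(X_i)$ and the ambient part of $\QDM(D)$ is known when $D$ is nef \cite{IMM}, and the Fourier--Laplace transform has been studied through symplectic cohomology in the monotone case \cite{PS}. But the two normal bundles of $D$ are dual, so $D$ can be nef on both sides only if they are numerically trivial. Wang and You \cite{WY} point to non-nef pairs as an essential difficulty in the conjecture, and this motivates their projective-log correspondence.

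In this paper we construct an algebraic filtered D-module satisfying \eqref{eq:expect} for every projective Tyurin degeneration. We do not construct the variety $\check V$.

\begin{remark}
As in \cite{WY}, the basic invariants have one distinguished relative marking and any number of others. We do not use the correspondence of \cite{WY}, and we do not evaluate these invariants. Instead we assemble them into a loop in $H^*(D)$ and study the differential equations it satisfies. The idea of using such a loop comes from symplectic field theory \cite{EGH}.
\end{remark}

\subsection{The basic setup}
Varieties are complex, all invariants have genus zero, and cohomology has rational coefficients. Put $H_Z=H^{\mathrm{even}}(Z)$, and give $H^{2p}(Z)$ degree $p$.

Let $\mathcal V\to B$ be a projective morphism from a smooth variety to a smooth curve, with general fiber $V$ of dimension $n\geq2$. Suppose that the fiber $V_0$ is the reduced transverse union of two smooth varieties $X_1,X_2$ along $D$. We call this a \emph{Tyurin degeneration} if $D$ is connected and anticanonical in both $X_i$. Write $N=c_1(N_{D/X_1})=-c_1(N_{D/X_2})$.

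Fix relatively ample line bundles $L_1,\ldots,L_r$ on $\mathcal V$, and put
\[
\Lambda=\QQ[[q_1,\ldots,q_r]],\qquad
Q^\beta=\prod_jq_j^{L_j\cdot\beta},\qquad
\delta_j=q_j\frac{\partial}{\partial q_j}.
\]
Let $\fm$ be the maximal ideal of $\Lambda$. We write $\Lambda\langle\,\cdot\,\rangle$ for an $\fm$-adically completed polynomial ring, and $R=\Lambda\langle x^{\pm1}\rangle$. The constant term in $x$ is denoted by $\CT$.

Let $\bar H_V$ be the image of $H_{V_0}\to H_V$ modulo the radical of the Poincar\'e pairing on this image. It equals $H_V$ if the monodromy acts trivially on $H_V$, for example if $D$ is a K3 surface. The small quantum product descends to $\bar H_V$. The \emph{A-model variation of $V$} is $\bar H_V\otimes\Lambda$, with the connection $\delta_j+L_j*$ and the filtration $F_p$ by classes of degree at most $p$.

For $u\in H^2(D)\otimes\fm R$, let $*$ be the quantum product of $D$ at the point $u$, with Novikov variables $Q^\beta x^{-N\cdot\beta}$. The \emph{A-model variation of $D$ along $u$} is $H_D\otimes R$, filtered in the same way, with the connection
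\begin{equation}\label{eq:Dconn}
x\partial_x+\nu*,\qquad \delta_j+(L_j+\delta_ju)*,\qquad\text{where }\nu=x\partial_xu-N.
\end{equation}

\begin{theorem}[Gluing of Landau--Ginzburg models]\label{thm:main}
For every Tyurin degeneration there are a loop $u\in H^2(D)\otimes\fm R$, a curve $C\simeq\PP^1_\Lambda$, and a $\mathcal D_{C/\Lambda}$-module $\cM$ with a good filtration $F$, whose connection extends flatly to the directions $\delta_j$. The $\fm$-adic completion of $C$ is the union of two discs $U_i=\Spf\Lambda\langle\theta_i\rangle$ meeting in the annulus $\Spf R$, and the following hold.
\begin{enumerate}
\item On the annulus, $(\cM,F)$ is the A-model variation of $D$ along $u$.
\item Let $t$ act on $M_i=\bigoplus_pz^p\,\Gamma(U_i,F_p\cM)$ as $-z\,\partial/\partial\theta_i$. The $\fm$-adic completion of $M_i[t^{-1}]$ is isomorphic to $H_{X_i}\otimes\Lambda\langle z,t^{\pm1}\rangle$. The operators $t\theta_i$ and $z\delta_j$, the latter taken at fixed $\theta_i$, become the quantum connection
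\[
zt\partial_t+(c_1(X_i)+t\partial_t\tau_i)*,\qquad z\delta_j+(L_j+\delta_j\tau_i)*
\]
of $X_i$ at a point $\tau_i\equiv0\bmod\fm$, with Novikov variables $Q^\beta t^{c_1(X_i)\cdot\beta}$.
\item The module $H^1_{\mathrm{dR}}(C/\Lambda,\cM)$, with its Hodge filtration and Gauss--Manin connection, is isomorphic to the A-model variation of $V$.
\item The form $\Omega=1\cdot dx/x$ extends to a trivialization of $F_0\cM\otimes\omega_C$, and its class is $1\in\bar H_V$. There are relative divisors $\Sigma_i\subset U_i$ of degree $\dim H_{X_i}$ such that $\cM$ is $\mathcal O_C$-coherent outside $\Sigma=\Sigma_1+\Sigma_2$. The flat Poincar\'e pairing of $D$ extends to $\cM$ outside $\Sigma$.
\end{enumerate}
\end{theorem}

Part (4) is the Calabi--Yau condition for the total space of the fibration, together with a description of its discriminant.

The data in the theorem are explicit. We have $u=\sum_{k>0}(s^1_kx^k+s^2_kx^{-k})$, where the classes $s^i_k$ are the unique solution of
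\begin{equation}\label{eq:match}
\int_Ds^2_k\,\alpha=k\corr{[\alpha]_k}_1,\qquad
\int_Ds^1_k\,\alpha=k\corr{[\alpha]_k}_2\qquad(\alpha\in H_D).
\end{equation}
Here $[\alpha]_k$ is an insertion of contact order $k$, and $\corr{\ }_i$ is the generating series of invariants of $(X_i,D)$ with any number of further insertions $\sum_k[s^i_k]_k$. The coordinate on the first disc is
\begin{equation}\label{eq:theta}
\theta_1=x+\sum_{k>0}k\corr{[1]_1,[\mathrm{pt}]_k}_1\,x^{-k},
\end{equation}
and $\theta_2$ is defined in the same way from $X_2$ and $x^{-1}$. For $s^1=0$, the series \eqref{eq:theta} is the proper Landau--Ginzburg potential of \cite{GRZ,You}. Thus each model has to be deformed before it can be glued, and \eqref{eq:match} says how.

\begin{corollary}[Periods]\label{cor:periods}
Let $y$ be an affine coordinate on $C$ with $y\equiv x\bmod\fm$. Let $J_D$ be the $J$-function of $D$ along $u$ and $J_V$ the small $J$-function of $V$, both normalized as $1+O(1/z)$.
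\begin{enumerate}
\item The function $\frac{d\log x}{dy}\,x^{-N}J_D|_{z=1}$ satisfies a linear differential equation of order at most $\dim H_D$ with coefficients in $\Lambda[y]$.
\item The Yukawa coupling $\bigl(\int_D\nu^{*(n-1)}\bigr)(dx/x)^{n+1}$ is a global section of $\omega_C^{\otimes(n+1)}(\Sigma)$.
\item With values in $H_D/NH_D$, we have $J_V|_D=\CT J_D=\frac1{2\pi i}\oint J_D\,\frac{dx}x$.
\end{enumerate}
\end{corollary}

Part (3) is a general A-model counterpart of the residue integrals for periods in \cite{DM} and \cite[Section 2.2]{DKY}.

\subsection{The comparisons used in the proof}
We compare $\QDM(V)$ and $H^1_{\mathrm{dR}}(C,\cM)$ with the cohomology of a single complex $\sC$ built from relative invariants:
\[
\underbrace{\QDM(V)\simeq H^1(\sC)}_{\text{degeneration formula}},\qquad
\underbrace{H^1(\sC)\simeq H^1_{\mathrm{dR}}(C,\cM)}_{\text{\v Cech computation}}.
\]
\begin{enumerate}
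\item Section~\ref{sec:flat} attaches to any smooth pair a two-term complex with a flat connection on its cokernel.
\item Section~\ref{sec:MV} glues two such complexes to form $\sC$ and proves the first comparison. This is a Mayer--Vietoris theorem for quantum connections, and it needs no Calabi--Yau condition.
\item Sections~\ref{sec:disc} and~\ref{sec:FL} construct $\cM$ on a disc by adding an insertion $t[1]_1$, and identify its Fourier--Laplace transform.
\item Section~\ref{sec:glue} glues the discs and proves the second comparison. The corollary is proved in Section~\ref{sec:periods}.
\end{enumerate}

\section{From relative invariants to a flat complex}\label{sec:flat}

In this section $\iota:D\hookrightarrow X$ is any smooth divisor in a smooth projective variety, and $N=\iota^*D$. Odd classes play no role: in a sum over trees with even insertions, induction from the leaves shows that all classes at the edges are even.

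\subsection{The loop of a pair}
Put
\[
T=H_X\oplus xH_D[x],\qquad T^\psi=T\oplus\psi\,(\ker\iota^*)[\psi].
\]
An element $b=(b_0,b_+)$ of $T$, with $b_+=\sum b_kx^k$, stands for the insertion $[b_0]_0+\sum_{k>0}[b_k]_k$, where $[b_0]_0$ is interior. The extra summand of $T^\psi$ consists of interior descendants and is needed only in Section~\ref{sec:FL}. We call $b\in T^\psi$ \emph{interior} if $b_+=0$ and \emph{relative} if $b=b_+$. A prime denotes $x\partial_x$, and $\dot b$ is the relative insertion $b_+'$.

Let $\cL=H_D[x^{\pm1}]$, with the pairing $\langle v_1,v_2\rangle=\CT\int_Dv_1v_2$. Let $\cK=H_X\oplus\cL$, with the sum of this pairing and the Poincar\'e pairing. We call the second component of an element of $\cK$ its \emph{loop}.

For a formal point $s$ of $T^\psi$ and formal Novikov variables, let
\[
\cF(s)=\sum_{\beta,l}\frac{Q^\beta}{l!}\langle s,\ldots,s\rangle^{(X,D)}_{0,l,\beta}.
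\]
Subscripts $a,b,c,\ldots\in T^\psi$ denote derivatives in $s$, regarded as tensors. Define series $\gamma$ and $w$, with values in $H_X$ and $x^{-1}H_D[x^{-1}]$, by
$\cF_b=\langle\gamma,b_0\rangle+\langle w,b_+\rangle$ for $b\in T$. Set
\[
u=\iota^*s_0+s_+-w',\qquad \nu=u'-N,\qquad \xi_{ab}=(\gamma_{ab},w_{ab}).
\]
We embed $T$ in $\cK$ by $b\mapsto\hat b=(b_0,u_b)$ and write $\hat T$ for the image. Then
\[
u_{ab}=-w_{ab}',\qquad \langle\xi_{ab},\hat c\rangle=\cF_{abc}.
\]
The second identity uses the fact that two loops with only negative powers of $x$ pair to zero, even after a constant is added to one of them. We will use this without comment.

Take the potential of $D$ with Novikov variables $Q^\beta x^{-N\cdot\beta}$. Let $\Phi$, $\sH$ and $*$ be its gradient, its Hessian operator and its quantum product at $u$. The chain rule and the divisor equation give
\begin{equation}\label{eq:H}
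\sH_a=u_a*,\qquad \sH'=\nu*+N\cup,\qquad \Phi_{ab}=u_a*u_b-\sH w_{ab}'.
\end{equation}
Let $P=\mathrm{id}\oplus(\nu*)$, a self-adjoint operator on $\cK$, and put
\[
p_{ab}=(0,u_a*u_b)+P\xi_{ab}.
\]

\begin{lemma}\label{lem:inputs}
The following identities hold.
\begin{enumerate}
\item $\cF_{[D]_0}=\cF_{\dot s}+\frac12\int_XDs_0^2$.
\item $\iota^*\gamma=\CT\Phi$.
\item $E(a,b;c,d):=\langle p_{ab},\xi_{cd}\rangle+\langle w_{ab},u_c*u_d\rangle$ is symmetric in $a,b,c,d\in T^\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the divisor equation. Indeed, the contact orders add up to $D\cdot\beta$, and $D\phi=0$ for $\phi\in\ker\iota^*$.

For the other parts we use the genus zero case of \cite{JPPZ}. If the signed contact orders add up to $N\cdot\beta$, the virtual class of connected rubber maps over $D$ pushes forward to the virtual class of $\overline{\mathcal M}_{0,l}(D,\beta)$. The powers of $x$ keep track of this condition.

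Part (2) is a form of the Hamilton--Jacobi equation of \cite{EGH}. Apply the degeneration formula \cite{Li} to the degeneration of $(X,D)$ to the normal cone. The new component is a $\PP^1$-bundle $Y\to D$, glued along a section $D_0$, and $D$ specializes to the opposite section $D_\infty$. Specialize one insertion $\iota_*\alpha$ to $D_\infty\alpha$, and pull back all the others from $X$. By the rigidification lemma \cite[Lemma 2]{MP}, the $Y$-vertex carrying $D_\infty\alpha$ gives the rubber invariant with insertion $\alpha$. At any other $Y$-vertex all insertions come from $D$. By localization for the fiberwise torus action, such a vertex vanishes unless it is a totally ramified cover of a fiber with no interior marking. In that case its weight $1/k$ cancels the edge multiplicity $k$. The graphs are therefore stars with a rubber vertex at the center. The markings at the center contribute $\iota^*s_0+s_+$, and the edges to $X$-vertices contribute $-w'$. The sum is $\CT\int_D\alpha\,\Phi$.

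For (3) we use the relative WDVV equation \cite[Proposition 7.5]{FWY}. It says that $\sum_\epsilon\corr{a,b,\epsilon}\corr{\epsilon^\vee,c,d}$ is symmetric in $a,b,c,d$. Here $\epsilon$ runs over a basis of insertions of all contact orders $k\in\mathbb Z$, and order $k$ is paired with order $-k$ by the Poincar\'e pairing. By \cite[Example 5.5]{FWY}, an invariant with exactly one negative contact order is a sum over the same stars, with the same edge multiplicities and with the negative marking at the center. Hence $\corr{[\alpha]_{-k},a,b}=\langle\alpha x^{-k},\Phi_{ab}\rangle$ for $k>0$, and the symmetric expression is
\[
\langle\gamma_{ab},\gamma_{cd}\rangle+\langle w_{ab},\Phi_{cd}\rangle+\langle\Phi_{ab},w_{cd}\rangle.
\]
Substitute \eqref{eq:H}. After integration by parts, the two terms containing $\sH$ add up to $\langle\sH'w_{ab},w_{cd}\rangle=\langle\nu*w_{ab},w_{cd}\rangle$. The result is $E(a,b;c,d)$.
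\end{proof}

\subsection{The product of two insertions}
Put $e=\dot s-[D]_0$. Differentiating Lemma~\ref{lem:inputs}(1) once and twice gives
\[
w_e=w',\qquad \gamma_{ce}=-\gamma_{\dot c}-Dc_0,\qquad w_{ce}=w_c'-w_{\dot c}.
\]
In particular $u_e=\nu$. For $\alpha\in H_D$ and $c\in T^\psi$, define
\begin{equation}\label{eq:g}
\begin{split}
g(\alpha)&=(-\iota_*\alpha,\ \alpha),\\
g_c&=\xi_{ce}+(0,u_c)=(-Dc_0-\gamma_{\dot c},\ \iota^*c_0+c_+-w_{\dot c}).
\end{split}
\end{equation}
If $c$ is interior, then $g_c=g(\iota^*c_0)$. For every $c$, the derivative of the loop of $g_c$ is $u_{\dot c}$.

Let $T^\perp\subset\cK$ be the annihilator of $\hat T$. It contains $g(\alpha)$. For relative $c$ we have $\langle g_c,\hat b\rangle=-\cF_{\dot cb}-\langle c_+,w_b'\rangle=0$, so it also contains $g_c$. An element of $T^\perp$ whose loop has only negative powers of $x$ is zero. Thus $T^\perp$ is spanned by the elements \eqref{eq:g}, and the nonnegative part of the loop identifies it with $H_D[x]$.

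Conversely, $\hat T$ is the annihilator of $T^\perp$. Modulo $\hat T$, any element of $\cK$ has the form $(0,v)$ with no positive powers in $v$. Its pairings with the elements \eqref{eq:g} then recover the coefficients of $v$.

\begin{proposition}\label{prop:product}
For $a,b\in T^\psi$ we have $p_{ab}\in\hat T$. For $g\in T^\perp$ with loop $v$, both $Pg$ and $(0,v')$ lie in $\hat T$.
\end{proposition}

The first assertion has the shape of an open WDVV equation \cite{HS}. For log Calabi--Yau pairs it extends the product rule for theta functions in \cite{Wang,You}.

\begin{proof}
Differentiate Lemma~\ref{lem:inputs}(2) twice and integrate by parts. By \eqref{eq:H},
\[
\iota^*\gamma_{ab}=\CT(u_a*u_b+\nu*w_{ab}),
\]
which says that $\langle p_{ab},g(\alpha)\rangle=0$. It remains to show that $S(a,b,c):=\langle p_{ab},g_c\rangle$ vanishes. Since $u_e=\nu$,
\[
S(a,b,c)=E(a,b;c,e)+\langle u_a*u_b,u_c\rangle.
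\]
So $S$ is symmetric. It vanishes when $c$ is interior, and hence when any argument is interior.

The loop of $p_{ab}$ is $\sH_au_b+(\sH'-N)w_{ab}$. It follows that
\[
\partial_dp_{ab}-\partial_ap_{db}=\bigl(0,(u_d*w_{ab}-u_a*w_{db})'\bigr).
\]
Also $\partial_dg_c=-\xi_{\dot cd}$. Integrating by parts, we get
\[
\partial_dS(a,b,c)-\partial_aS(d,b,c)=E(d,b;\dot c,a)-E(a,b;\dot c,d)=0.
\]
Taking $d=[D]_0$ gives $\partial_{[D]_0}S(a,b,c)=0$.

Now let $a,b,c$ be relative, each of a single contact order. By the divisor equation, $\partial_{[D]_0}$ multiplies the coefficient of $Q^\beta$ in $S(a,b,c)$ by $D\cdot\beta$. In each monomial, $D\cdot\beta$ is the sum of the contact orders of $a,b,c$ and of the factors from $s$, because we have taken the constant term in $x$. This sum is positive, so $S=0$. Hence $p_{ab}\in\hat T$.

The element $(0,v')$ is zero for $g=g(\alpha)$, and it is the image of $\dot c$ for $g=g_c$. Next, $Pg_c=p_{ce}\in\hat T$. This gives $\langle Pg(\alpha),g_c\rangle=\langle g(\alpha),Pg_c\rangle=0$. Finally,
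\[
\langle Pg(\alpha_1),g(\alpha_2)\rangle=\langle(N\cup+\nu*)\alpha_1,\alpha_2\rangle=\langle\sH'\alpha_1,\alpha_2\rangle=0.
\]
Thus $Pg(\alpha)\in\hat T$.
\end{proof}

Define $a\circ b\in T$ by $\widehat{a\circ b}=p_{ab}$. On $\cK[z]$ define
\[
\sd=\mathrm{id}\oplus(z\,x\partial_x+\nu*).
\]
By Proposition~\ref{prop:product}, it restricts to a map $\sd:T^\perp[z]\to T[z]$. We write $\rho(b)=u_b$ for the loop of $\hat b$.

\subsection{The connection}
We now specialize $Q^\beta$ and $s$ to values in $\Lambda$, $\Lambda\langle t\rangle$ or $\Lambda\langle t^{\pm1}\rangle$. All modules are tensored with this ring and completed $\fm$-adically, without change of notation. We only use specializations at which the series above converge. This holds if $Q^\beta=\prod q_j^{L_j\cdot\beta}$ with $L_j$ ample, the interior part of $s$ vanishes modulo $\fm$, and $s_+$ has coefficients in $H^0(D)$ modulo $\fm$. The reason is that a curve of class $\beta$ has at most $D\cdot\beta$ relative markings.

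A derivation $\delta$ of the coefficient ring has \emph{type} $L\in H^2(X)$ if $\delta Q^\beta=(L\cdot\beta)Q^\beta$. For such a derivation put
\[
a=a(\delta)=[L]_0+\delta s-L\,s^\psi/\psi,
\]
where $s^\psi$ is the descendant part of $s$. By the divisor equation, for constant $b,c\in T$,
\begin{equation}\label{eq:type}
u_a=\iota^*L+\delta u,\qquad u_{ab}=\delta u_b,\qquad \cF_{abc}=\delta\cF_{bc}+\int_XLb_0c_0.
\end{equation}
Let $\nabla^D_\delta=z\delta+u_a*$ on $\cL[z]$, and $\nabla^0_\delta=z\delta\oplus\nabla^D_\delta$ on $\cK[z]$. The quantum connection of $D$ is flat. Hence these operators commute with $\sd$, and with each other when the derivations commute. On $T[z]$ define $\nabla_\delta b=z\delta b+a\circ b$. Since $u_{ab}=-w_{ab}'$, we have
\begin{equation}\label{eq:key}
\widehat{\nabla_\delta b}=\nabla^0_\delta\hat b+\sd\,\xi_{ab}.
\end{equation}

\begin{proposition}\label{prop:flat}
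For $g\in T^\perp[z]$, the element $\eta=\nabla^0_\delta g+\xi_{a,\sd g}$ lies in $T^\perp[z]$, and $\nabla_\delta\sd g=\sd\eta$. Commuting derivations induce commuting operators on $T[z]/\sd T^\perp[z]$.
\end{proposition}

\begin{proof}
Put $\{k_1,k_2\}=\langle k_1(z),k_2(-z)\rangle$. Then $\sd$ is self-adjoint for this pairing, and
$\{\nabla^0_\delta k_1,k_2\}-\{k_1,\nabla^0_\delta k_2\}=z\delta\{k_1,k_2\}$. For $c\in T$, equation \eqref{eq:key} gives
\[
\{\nabla^0_\delta g,\hat c\}=\{g,\nabla^0_\delta\hat c\}=-\{\sd g,\xi_{ac}\}=-\cF_{a,c,\sd g}.
\]
Hence $\eta\in T^\perp[z]$, and $\nabla_\delta\sd g=\sd\eta$ follows from \eqref{eq:key}.

Let $\varepsilon$ commute with $\delta$, and put $b=a(\varepsilon)$. For constant $c$,
\[
\widehat{\nabla_\delta\nabla_\varepsilon c}=\nabla^0_\delta\nabla^0_\varepsilon\hat c+\sd\bigl(\nabla^0_\delta\xi_{bc}+\xi_{a,b\circ c}\bigr).
\]
The pairing of the last bracket with $\hat d$, for constant $d\in T$, is
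\[
z\delta\cF_{bcd}+\langle w_{bc},u_a*u_d\rangle+\langle p_{bc},\xi_{ad}\rangle
=z\delta\varepsilon\cF_{cd}+E(b,c;a,d).
\]
This is symmetric in $\delta$ and $\varepsilon$. So the commutator takes values in $\sd T^\perp[z]$.
\end{proof}

\section{Degenerating the quantum connection}\label{sec:MV}

Let $V\rightsquigarrow X_1\cup_DX_2$ be as in the introduction, except that $D$ need not be anticanonical. Put
\[
\sA=\{(\phi_1,\phi_2)\in H_{X_1}\oplus H_{X_2}:\ \phi_1|_D=\phi_2|_D\}.
\]
The map $H_{V_0}\to\sA$ is onto, and the Poincar\'e pairing of $V$ is $\int_{X_1}+\int_{X_2}$. The annihilator $\sA^\perp$ consists of the pairs $(\iota_{1*}\alpha,-\iota_{2*}\alpha)$, and these lie in $\sA$. Hence $\bar H_V=\sA/\sA^\perp$ is the middle cohomology of
\begin{equation}\label{eq:weight}
H_D\longrightarrow H_{X_1}\oplus H_{X_2}\longrightarrow H_D.
\end{equation}

\subsection{Matching the two loops}
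Apply Section~\ref{sec:flat} to both pairs, using $x^{-1}$ in place of $x$ for $X_2$. On that side a prime therefore means $-x\partial_x$. Fix the interior parts of $s^1$ and $s^2$. We require that they vanish modulo $\fm$ and that $(s^1_0,s^2_0)\in\sA$, so that they come from an insertion $\mathbf s$ on $V$. We assume that $Q^\beta\in\fm$ for every nonzero curve class on $X_1$, and that all series converge.

\begin{lemma}\label{lem:match}
There are unique $s^1_+,s^2_+$ with $u^1=u^2$. At this point, the map $(b^1,b^2)\mapsto\rho(b^1)-\rho(b^2)$ is a bijection from pairs of relative insertions to loops with zero constant term.
\end{lemma}

\begin{proof}
The equations are $s^2_+=-(w^1)'$ and $s^1_+=-(w^2)'$. The series $w^1$ has coefficients in $\fm$, so iteration converges to a unique solution. Modulo $\fm$, we have $\rho(b^1)=b^1_+$, while $\rho(b^2)$ is $b^2_+$ plus positive powers of $x$. The map is therefore bijective modulo $\fm$, and hence bijective.
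\end{proof}

We work at this point and write $u$ for the common loop. On $\cL[z]$ the two sides have the same product $*$, and $\sd_1=-\sd_2=:\sd$.

For a variation $b$ of $\mathbf s$, let $b^i$ be the resulting variation of $s^i$. By Lemma~\ref{lem:match}, $(b^1,b^2)$ is the only pair with the given interior parts and with $u_{b^1}=u_{b^2}$. Suppose that $\delta$ has type $L\in\sA$, and let $a=L+\delta\mathbf s-L\mathbf s^\psi/\psi$. Then \eqref{eq:type} shows that $a^i$ is the vector $a(\delta)$ for the pair $(X_i,D)$.

The degeneration formula \cite{Li} expresses the potential $\cF^V(\mathbf s)$ as a sum over bipartite trees. The vertices carry relative invariants, and an edge of contact order $k$ carries $k$ times the diagonal of $D$. The iteration in Lemma~\ref{lem:match} shows that $s^i_+$ is the sum over all branches that can be attached to an $X_i$-vertex. A tree with three distinguished markings has a unique vertex at which they lie in three different directions. Summing around this vertex gives
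\begin{equation}\label{eq:three}
\cF^V_{abc}=\cF^1_{a^1b^1c^1}+\cF^2_{a^2b^2c^2}.
\end{equation}

\subsection{The glued complex}
Let $\sC$ be the complex, in degrees $0,1,2$,
\begin{gather*}
T_1^\perp[z]\oplus T_2^\perp[z]\longrightarrow T_1[z]\oplus T_2[z]\oplus\cL[z]\longrightarrow\cL[z],\\
(g^1,g^2)\mapsto(\sd_1g^1,\ \sd_2g^2,\ v^1+v^2),\qquad
(b^1,b^2,h)\mapsto\rho(b^1)-\rho(b^2)-\sd h,
\end{gather*}
where $v^i$ is the loop of $g^i$. Define
\begin{equation}\label{eq:Cconn}
\nabla_\delta(b^1,b^2,h)=\bigl(\nabla_\delta b^1,\ \nabla_\delta b^2,\ \nabla^D_\delta h+w^1_{a^1b^1}+w^2_{a^2b^2}\bigr).
\end{equation}
This operator preserves cocycles by \eqref{eq:key}. By Proposition~\ref{prop:flat}, it sends the coboundary of $(g^1,g^2)$ to that of $(\eta^1,\eta^2)$.

\begin{theorem}[Mayer--Vietoris]\label{thm:MV}
The complex $\sC$ is quasi-isomorphic to \eqref{eq:weight} with scalars extended. The map $b\mapsto(b^1,b^2,0)$ induces an isomorphism $\bar H_V[z]\simeq H^1(\sC)$. It identifies the quantum connection $z\delta+a*$, where $\langle a*b,c\rangle=\cF^V_{abc}$, with \eqref{eq:Cconn}.
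\end{theorem}

\begin{proof}
For relative $c$, the loop of $g_c$ has zero constant term and has derivative $\rho(\dot c)$. By Lemma~\ref{lem:match}, the map $(g^1,g^2)\mapsto v^1+v^2$ is therefore onto, and its kernel consists of the pairs $(g(\alpha),-g(\alpha))$. So $\sC$ is quasi-isomorphic to its subcomplex
\[
H_D[z]\to T_1[z]\oplus T_2[z]\to\cL[z].
\]
Taking interior parts and constant terms maps this subcomplex onto \eqref{eq:weight}. The kernel is acyclic by Lemma~\ref{lem:match}. This proves the first two assertions.

Let $b\in\sA$ be constant. The interior parts of $\nabla_\delta(b^1,b^2,0)$ are the classes $\gamma^i_{a^ib^i}$. Choose $g^i\in T_i^\perp$ with $v^1+v^2=w^1_{a^1b^1}+w^2_{a^2b^2}$, and subtract the coboundary of $(g^1,g^2)$. We obtain a cocycle with $h=0$. Its interior part $\phi\in\sA$ consists of the first components of the elements $\xi^i_{a^ib^i}-g^i$. The loops of these two elements add up to zero. For $c\in\sA$ we have $u_{c^1}=u_{c^2}$, and so
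\[
\langle\phi,c\rangle=\sum_i\bigl\langle\xi^i_{a^ib^i}-g^i,\ \widehat{c^i}\bigr\rangle=\sum_i\cF^i_{a^ib^ic^i}=\cF^V_{abc}
\]
by \eqref{eq:three}. Thus $a*$ is well defined on $\bar H_V$, and $\phi=a*b$.
\end{proof}

\section{The D-module on a disc}\label{sec:disc}

Let $D\subset X$ be a smooth connected anticanonical divisor, and let $Q^\beta=\prod q_j^{L_j\cdot\beta}$ with $L_j$ ample. Fix a relative insertion $s$ with coefficients in $H^2(D)\otimes\fm$. We work at the point $s+t[1]_1$. Objects at this point carry a tilde when we need to distinguish them from their values at $t=0$.

Give $t$ and $z$ degree one, and give $q_j$ and $x$ degree zero. The virtual dimension with $l$ markings is $n-3+l$, so everything in Section~\ref{sec:flat} is homogeneous. In this section and in Section~\ref{sec:glue}, we replace each module by the direct sum of its homogeneous parts. The loop $\tilde u$ has degree one, so
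\[
\tilde u=u+t\theta,\qquad u\in H^2(D)\otimes\fm R,\qquad\theta\in R.
\]
Here $\theta$ is given by \eqref{eq:theta}. Since $\theta\equiv x\bmod\fm$, the element $\theta'$ is a unit and $R=\Lambda\langle\theta^{\pm1}\rangle$. Put $A=\Lambda\langle\theta\rangle$.

By the string equation, the product of $D$ does not depend on $t$. Therefore, on loops,
\begin{equation}\label{eq:tilde}
\td=\sd+t\theta',\qquad \tilde\nabla^D_{\partial_t}=z\partial_t+\theta,\qquad
\tilde\nabla^D_{\delta_j}=\nabla^D_{\delta_j}+t\,\delta_j\theta.
\end{equation}
Define
\[
M=\bigoplus_{p\geq0}M_p=T[z,t]\big/\td\,\tilde T^\perp[z],\qquad \Theta=\nabla_{\partial_t},\qquad\nabla_j=\nabla_{\delta_j}.
\]
By Proposition~\ref{prop:flat}, the operators $\Theta$ and $\nabla_j$ act on $M$ and commute with one another. Moreover $[\Theta,t]=z$ and $[\nabla_j,t]=0$. We let $\theta$ act on $M$ as $\Theta$. Then $-t$ and $\nabla_j$ define a flat $z$-connection, in the directions $\partial/\partial\theta$ and $\delta_j$ at fixed $\theta$.

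\subsection{Restriction to the annulus}
Let $b\in T[z,t]$ have class $m\in M$. Since $\theta'$ is a unit, division with remainder in $t$ gives a unique expression
\begin{equation}\label{eq:division}
\tilde\rho(b)=\omega(m)+\td\,k(b),\qquad \omega(m)\in\cL[z],\quad k(b)\in\cL[z,t].
\end{equation}
The remainder depends only on $m$. Put $\sigma(m)=\omega(m)/\theta'$, so that $\sigma(m)\,d\theta=\omega(m)\,dx/x$. Fix $j$, write $a=a(\delta_j)$, and put $\kappa=-\delta_j\theta/\theta'$. The vector field $\delta_j+\kappa x\partial_x$ kills $\theta$.

We apply \eqref{eq:key} and \eqref{eq:tilde} to \eqref{eq:division}, and rewrite $t\theta'v$ as $\td v-\sd v$. This gives
\begin{gather}
\sigma(\Theta m)=\theta\sigma(m),\qquad \omega(-tm)=\sd\sigma(m),\label{eq:res1}\\
\omega(\nabla_jm)=\nabla^D_{\delta_j}\omega(m)+\sd\bigl(\kappa\omega(m)\bigr),\label{eq:res2}\\
k(\nabla_jb)=\tilde\nabla^D_{\delta_j}k(b)+\tilde w_{ab}-\kappa\omega(m).\label{eq:res3}
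\end{gather}
Equation \eqref{eq:res2} is equivalent to $\sigma(\nabla_jm)=(\nabla^D_{\delta_j}+\kappa\sd)\sigma(m)$. Thus $\sigma$ intertwines the connection on $M$ with the quantum connection of $D$ along $u$.

\begin{proposition}\label{prop:disc}
The module $M$ has no $z$-torsion, each $M_p$ is a finite $A$-module, and $M_p=zM_{p-1}+tM_{p-1}$ for $p>n$. The map $\sigma$ induces isomorphisms $M_p\otimes_AR\simeq\cL[z]_p$. The module $M_0$ is free on $[1]_0$, and $\omega([1]_0)=1$.
\end{proposition}

\begin{proof}
Modulo $\fm$ we have $w=0$. The space $\tilde T^\perp$ then consists of the pairs $(-\iota_*\CT v,v)$ with $v$ polynomial in $x$, and
\begin{equation}\label{eq:classical}
\begin{split}
\td(-\iota_*\CT v,\ v)&=\bigl(-\iota_*\CT v,\ txv+zv'-Nv\bigr),\\
\Theta(\phi,v)&=\bigl(z\partial_t\phi,\ (z\partial_t+x)v\bigr).
\end{split}
\end{equation}
The leading term in $x$ shows that $\td$ is injective modulo $\fm$, and also modulo $(\fm,z)$. The first fact makes $\td$ split injective over $\Lambda$ in each degree. So $M_p$ is complete and is an $A$-module. The second makes $\td$ injective modulo $z$, so $M$ has no $z$-torsion.

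By \eqref{eq:classical}, $T[z,t]_p/\fm$ is generated over $\QQ[\Theta]$ by the finite-dimensional space of elements of degree at most one in $x$. Hence $M_p$ is finite over $A$. The formula for $p>n$ holds because $T$ lies in degrees at most $n$.

Since $\cL[z]_p$ is finite free over $R$, it suffices to check that $\sigma$ induces an isomorphism modulo $\fm$. There, the loop maps from $T[z,t]$ and from $\tilde T^\perp[z]=H_D[x,z,t]$ to $\cL[z,t]$ commute with $z\partial_t+x$. This operator is invertible on $\cL[z,t]$. It is locally nilpotent on the kernels and cokernels of both maps, because $\partial_t$ and $x$ are. Hence
\[
(M/\fm)[\Theta^{-1}]=\cL[z,t]/\td\cL[z,t]=\cL[z]\pmod\fm.
\]

Finally, $M_0/\fm=\QQ[x]$ is generated by $[1]_0$. The string equation gives $\omega([1]_0)=1$, so $[1]_0$ generates freely.
\end{proof}

Thus $M$ is the Rees module of a D-module on $\Spf A$ with a good filtration, and on the annulus it is the A-model variation of $D$ along $u$.

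\subsection{The discriminant and the pairing}
By \eqref{eq:classical}, the map
\begin{equation}\label{eq:basis}
H_X[z,t]\oplus\tilde T^\perp[z]\longrightarrow T[z,t],\qquad(\phi,g)\mapsto[\phi]_0+\td g,
\end{equation}
is bijective modulo $\fm$ once $t$ is inverted. So $M/(z,t-1)$ is free over $\Lambda$ of rank $\dim H_X$. Let $\chi\in\Lambda[\theta]$ be the characteristic polynomial of $\Theta$ on it. Modulo $\fm$ this operator is the cup product with $D$, so $\chi\equiv\theta^{\dim H_X}$.

\begin{lemma}\label{lem:disc}
For large $p$, the polynomial $\chi$ kills $M_p/zM_{p-1}$. For $m_1\in M_{p_1}$ and $m_2\in M_{p_2}$, put
\[
I(m_1,m_2)=\int_D\sigma(m_1)(z)\,\sigma(m_2)(-z).
\]
Then $\chi^\ell I(m_1,m_2)\in A[z]$ whenever $\ell\geq0$ and $\ell>p_1+p_2-n+1$.
\end{lemma}

\begin{proof}
The module $M/zM$ is finite and graded over $A[t]$. Its parts of large degree are therefore isomorphic to $M/(z,t-1)$, which is killed by $\chi$. This proves the first assertion. It also shows that $\chi M[t^{-1}]\subset zM[t^{-1}]$.

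The operator $\td$ is invertible on $\cK[z]((t^{-1}))$. Put $\Pi(b,c)=\{\td^{-1}\hat b,\hat c\}$. This pairing descends to $M$, since $\td$ is self-adjoint. By \eqref{eq:division}, $\Pi(m_1,m_2)$ differs from $\{\td^{-1}\omega(m_1),\omega(m_2)\}$ by a polynomial in $t$. Its coefficient of $t^{-1}$ is therefore
\[
\CT\bigl(I(m_1,m_2)\,\theta'\bigr)=\operatorname{Res}_\theta I(m_1,m_2)\,d\theta.
\]
This coefficient lies in $\Lambda z^{p_1+p_2-n+1}$ by homogeneity. For $f\in A$, the series $\Pi(f\chi^\ell m_1,m_2)$ is divisible by $z^\ell$. Hence $\operatorname{Res}_\theta f\chi^\ell I(m_1,m_2)\,d\theta=0$ for all $f\in A$. So $\chi^\ell I(m_1,m_2)$ has no negative powers of $\theta$.
\end{proof}

\section{The Fourier--Laplace transform}\label{sec:FL}

We keep the notation of Section~\ref{sec:disc} and work over $\Lambda\langle t^{\pm1}\rangle$.

\begin{proposition}\label{prop:FL}
There is a point $\tau\equiv0\bmod\fm$ such that the completion of $M[t^{-1}]$, with the operators $t\Theta$ and $\nabla_j$, is isomorphic to the quantum D-module of $X$ at $\tau$, with Novikov variables $Q^\beta t^{D\cdot\beta}$.
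\end{proposition}

\begin{proof}
We apply Theorem~\ref{thm:MV} to the degeneration of $V=X$ to $X\cup_{D_0}Y$, where $\pi:Y\to D$ is the bundle used in Lemma~\ref{lem:inputs}. Give a class on $X_1=X$ the weight $Q^\beta$, and give a class on $X_2=Y$ the weight $Q^{\pi_*\beta}t^{D_\infty\cdot\beta}$. The weight on the general fiber is then $Q^\beta t^{D\cdot\beta}$. The series on $Y$ converge at points $s^2\equiv0\bmod\fm$, because the dimension constraint bounds $D_\infty\cdot\beta$ in terms of the number of markings and the powers of $\psi$.

We take no interior insertion on $X_1$, and look for one of the form
\[
\mathbf s=\sum_{j\geq0}\alpha_jD_\infty\psi^j,\qquad \alpha_j\in H_D,\quad\alpha_j\equiv0\bmod\fm,
\]
on $Y$, such that the matching point has $s^1=s+t[1]_1$. This condition prescribes $s^2_+=-(w^1)'$, which vanishes modulo $\fm$. It remains to solve
\begin{equation}\label{eq:cap}
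-(w^2)'=s_++tx
\end{equation}
for $\mathbf s$.

Only multiples of the fiber class contribute modulo $\fm$. In degree $k$, with one relative marking and $l$ interior markings, the moduli space has relative virtual dimension $k-1+l$ over $D$. For $l=0$, only $k=1$ contributes, so \eqref{eq:cap} holds modulo $\fm$. For $l=1$, the insertion $\alpha D_\infty\psi^j$ contributes only if $k\leq j+1$. When $k=j+1$, the fiber integral is the invariant $\langle\mathrm{pt}\,\psi^{k-1},[1]_k\rangle=1/k!$ of $(\PP^1,\infty)$; see \cite{OP}. The linearization of \eqref{eq:cap} modulo $\fm$ is thus
\[
\alpha D_\infty\psi^{k-1}\longmapsto\frac{t^k}{(k-1)!}\,\alpha x^k+(\text{lower positive powers of }x).
\]
It is bijective, so \eqref{eq:cap} can be solved order by order in $\fm$. This is the triangularity used in \cite{MP}.

For $\phi\in H_X=\bar H_V$, take the lift $b=(\phi,\pi^*\iota^*\phi)\in\sA$. By Theorem~\ref{thm:MV}, the map from $H_X[z]$ to the completion of $M[t^{-1}]$ given by $\phi\mapsto[b^1]$ commutes with the connections. The same dimension count gives $b^1\equiv[\phi]_0\bmod\fm$. By \eqref{eq:basis}, the map is an isomorphism.

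It remains to remove the descendants. Define $\tau$ by $\langle\tau,\phi\rangle=\cF^V_{1,\phi}(\mathbf s)$. The Dijkgraaf--Witten relation \cite{DW} says that $\cF^V_{bc}(\mathbf s)=\cF^V_{bc}(\tau)$ for primary $b,c$. So, for a derivation $\delta$ of type $L$,
\[
\cF^V_{abc}(\mathbf s)=\delta\cF^V_{bc}+\int_XLbc=\bigl\langle(L+\delta\tau)*_\tau b,\ c\bigr\rangle.
\]
The derivations $t\partial_t$ and $\delta_j$ have types $D=c_1(X)$ and $L_j$ on $V$. This proves the proposition.
\end{proof}

Setting $z=0$ and $t=1$ shows that $\chi$ is the characteristic polynomial of $(c_1(X)+t\partial_t\tau)*_\tau$. As $\tau$ is homogeneous of degree one, this operator is quantum multiplication by the Euler field.

\section{Gluing the discs and the conclusion}\label{sec:glue}

We return to a Tyurin degeneration and take $\mathbf s=0$ in Section~\ref{sec:MV}. The matching equations are then \eqref{eq:match}. By homogeneity, their solution has coefficients in $H^2(D)\otimes\fm$. Section~\ref{sec:disc} applies to both sides and gives subrings $A_i=\Lambda\langle\theta_i\rangle$ of $R$ and modules $M^1,M^2$.

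Glue $\Spf A_1$ and $\Spf A_2$ along $\Spf R$. Since $\theta_1\equiv x$ and $\theta_2\equiv x^{-1}$, the result is a smooth formal deformation of $\PP^1$. It is therefore the completion of a curve $C\simeq\PP^1_\Lambda$.

By Proposition~\ref{prop:disc}, the modules $M^1_p$ and $M^2_p$ glue along $\cL[z]_p$ to a coherent formal sheaf. The inclusions given by $z$ and the connections glue as well. A first-order differential operator is a linear map from a coherent sheaf of jets. So Grothendieck's existence theorem \cite[Sections 4--5]{EGA} algebraizes the sheaves, the inclusions and the connections, and it preserves cohomology. Call the resulting sheaves $F_p\cM$, and let $\cM$ be their union.

The Rees complex of filtered de Rham cohomology is computed by the \v Cech complex $\check\sC$:
\begin{gather*}
M^1\oplus M^2\longrightarrow M^1\oplus M^2\oplus\cL[z]\longrightarrow\cL[z],\\
(f^1,f^2)\mapsto\bigl(-tf^1,\,-tf^2,\ \sigma(f^1)+\sigma(f^2)\bigr),\\
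(m^1,m^2,h)\mapsto\omega(m^1)-\omega(m^2)-\sd h.
\end{gather*}
Here $(f^1,f^2)$ stands for the sections $f^1$ and $-f^2$, and $(m^1,m^2)$ stands for the forms $m^1d\theta_1$ and $-m^2d\theta_2$. On $U_i$, lift $\delta_j$ to the vector field that kills $\theta_i$. The Gauss--Manin connection \cite{KO} acts by the Lie derivatives along these lifts, with a correction on the annulus by the contractions:
\begin{equation}\label{eq:GM}
(m^1,m^2,h)\mapsto\bigl(\nabla_jm^1,\ \nabla_jm^2,\ \nabla^D_{\delta_j}h+\kappa^1\omega(m^1)+\kappa^2\omega(m^2)\bigr).
\end{equation}

\begin{proposition}\label{prop:cech}
The graded complexes $\check\sC$ and $\sC$ are quasi-isomorphic. The induced isomorphism on $H^1$ identifies \eqref{eq:GM} with \eqref{eq:Cconn}.
\end{proposition}

\begin{proof}
We first work on one side. Let
\[
G=\{(f,b)\in M\oplus T[z,t]:\ [b]=-tf\},
\]
and consider the complex $G\to T[z,t]$ given by $(f,b)\mapsto b$. It maps onto the complex $-t:M\to M$. The kernel is the identity map of $\td\tilde T^\perp[z]$, which is acyclic.

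It also maps onto $\sd:T^\perp[z]\to T[z]$. To define this map, lift $f$ to $c\in T[z,t]$, write $b=-tc+\td g$, and set $t=0$ in $g$ and $b$. Another lift changes $g$ by a multiple of $t$. If $g$ is divisible by $t$, we can choose $c$ so that $g=0$. So the kernel is the bijection $\{([c],-tc)\}\to tT[z,t]$, which is again acyclic.

We now have two maps from $G\to T[z,t]$ to the complex $\sd:\cL[z]\to\cL[z]$. They are homotopic through $b\mapsto k(b)|_{t=0}$. Indeed, let $v$ be the loop of $g$. Then \eqref{eq:division} and \eqref{eq:tilde} give, at $t=0$,
\[
\rho(b)-\omega([b])=\sd\,k(b),\qquad v-\sigma(f)=k(-tc+\td g).
\]
Taking cones for the two sides together proves the first assertion. The map on $H^1$ is
\[
\Psi(m^1,m^2,h)=\bigl(b^1,\ b^2,\ h+k(b^1)+k(b^2)\bigr)\big|_{t=0},
\]
where $b^i$ is any lift of $m^i$.

Apply $\Psi$ to the right-hand side of \eqref{eq:GM}, using the lifts $\nabla_jb^i$. By \eqref{eq:res3}, the terms $\kappa^i\omega(m^i)$ cancel. The last component becomes
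\[
\nabla^D_{\delta_j}\bigl(h+k(b^1)+k(b^2)\bigr)+w^1_{a^1b^1}+w^2_{a^2b^2},
\]
evaluated at $t=0$. This is \eqref{eq:Cconn}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:disc} shows that the filtration is good and proves (1). Part (2) is Proposition~\ref{prop:FL}.

By Theorem~\ref{thm:MV} and Proposition~\ref{prop:cech}, the cohomology of $\check\sC$ is free over $\Lambda[z]$. Hence the filtered de Rham complex is strict. The same results give a graded isomorphism $H^1(\check\sC)\simeq\bar H_V\otimes\Lambda[z]$ that takes the Gauss--Manin connection to $z\delta_j+L_j*$. Setting $z=1$ proves (3).

The form $\Omega$ is the cocycle $([1]_0,[1]_0,0)$. It generates $F_0\cM\otimes\omega_C$ by Proposition~\ref{prop:disc}, and $\Psi$ sends it to the class $1$. Let $\Sigma_i$ be the divisor $\chi_i=0$. It has degree $\dim H_{X_i}$ and misses the annulus. By Lemma~\ref{lem:disc}, the filtration is eventually constant outside $\Sigma$, so $\cM$ is $\mathcal O_C$-coherent there. The same lemma gives pairings $F_{p_1}\cM\otimes F_{p_2}\cM\to\mathcal O(\ell\Sigma)$ on the completion, and these algebraize. This proves (4).
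\end{proof}

\section{Periods and the case of surfaces}\label{sec:periods}

\subsection{The period formulas}
\begin{proof}[Proof of Corollary~\ref{cor:periods}]
Define $S_D$ by
\[
\int_D(S_D\alpha_1)\alpha_2=\int_D\alpha_1\alpha_2+\corr{\alpha_1,\alpha_2/(z-\psi)}^D,
\]
evaluated along $u$. Then $J_D=S_D1$. This is the standard fundamental solution, and it satisfies
\[
S_D\,\sd=(zx\partial_x-N)S_D,\qquad S_D\nabla^D_{\delta_j}=(z\delta_j+L_j)S_D.
\]
At the generic point of $C$, the module $\cM$ has rank $\dim H_D$. So the rational section $\Omega/dy$ is killed by an operator of at most this order with coefficients in $\Lambda[y]$. Applying $x^{-N}S_D$ at $z=1$ gives (1).

For (2), take $m_1=[1]_0$ and $m_2=t^{n-1}m_1$ in Lemma~\ref{lem:disc}. Then
\[
I(m_1,m_2)=\pm(\theta')^{-n-1}\int_D\nu^{*(n-1)},
\]
and we may take $\ell=1$. So the Yukawa coupling is a section of $\omega_C^{\otimes(n+1)}(\Sigma)$ on both discs, and hence on $C$.

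For (3), put $\Xi(b^1,b^2,h)=\CT\bigl(S_D\rho(b^1)\bigr)$ modulo $NH_D$. Since $\CT(S_D\sd v)$ is a multiple of $N$, the map $\Xi$ is defined on $H^1(\sC)=\bar H_V[z]$. By \eqref{eq:key}, it satisfies $\Xi\nabla_{\delta_j}=(z\delta_j+L_j)\Xi$. Modulo $\fm$ it is restriction to $D$. The map $b\mapsto(S_Vb)|_D$, where $S_V$ is the fundamental solution of $V$, has the same two properties.

Let $q^d\Xi_d$ be a term of lowest order in the difference of these maps. Then $d\neq0$, and $zd_j\Xi_d=\Xi_dL_j-L_j\Xi_d$ for all $j$. The right-hand side is a nilpotent operator applied to $\Xi_d$, so $\Xi_d=0$. Hence the maps agree. Evaluating them on $1$ gives (3).
\end{proof}

\subsection{Surfaces}
Suppose that $V$ is a K3 surface, the $X_i$ are rational, and $D$ is an elliptic curve. Then $\cM$ has generic rank $2$, the divisor $\Sigma$ has degree $24$, and $\bar H_V$ has dimension $20$. The Yukawa coupling is a section of a line bundle of degree $18$. These are the numbers for a general elliptic K3 surface in Weierstrass form, where the numerator of the coupling is $2g_2\,dg_3-3g_3\,dg_2$.

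Lemma~\ref{lem:disc} can also be checked on a single disc. For a plane cubic and $s=0$, the invariants of lines are $\langle[1]_3\rangle=9$ and $\langle[1]_1,[\mathrm{pt}]_2\rangle=1$. Modulo $q^2$, this gives $\theta=x+2qx^{-2}$ and $\int_D\nu=-9-81qx^{-3}$. Hence
\[
(\theta')^{-3}\int_D\nu\equiv\frac{-9}{\theta^3-27q}\pmod{q^2}.
\]
The denominator is the characteristic polynomial of quantum multiplication by $c_1(\PP^2)$.

\begin{remark}
Theorem~\ref{thm:main} concerns filtered D-modules. It is algebraic along $C$ and formal in the Novikov variables. We have not shown that $\cM$ has regular singularities or an integral structure, or that it comes from a family of varieties. The geometric form of the conjecture of \cite{DHT} is therefore not proved here.
\end{remark}

\end{document}
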